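# Linear equations in primes with prescribed primitive roots, without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frei and Tinková counted linear patterns of finite complexity in primes with prescribed primitive roots, assuming the Riemann hypothesis for Kummer fields. We prove a lower bound of the correct order without that hypothesis, for arbitrary bases and complexity, under an explicit local condition. The main new result is that $\Lambda(n)F(n-c)$ is orthogonal to nilsequences when $F$ is, for example, the Möbius function or the balanced indicator of having a very large prime factor. The method also gives infinitely many primes $p$ for which $p-1$ has a prime factor exceeding $p/(\log p)^C$.

## 1. Introduction

A system $\Psi=(\psi_1,\dots,\psi_t):\mathbb Z^s\to\mathbb Z^t$ of non-constant affine-linear forms has *finite complexity* if no two linear parts are proportional. It has *size at most $B$ at scale $N$* if its linear coefficients are bounded by $B$ and its constant terms by $BN$.

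### Previous results

Frei and Tinková [FT] gave an asymptotic formula for the number of $n$ such that each $\psi_i(n)$ is a prime with a prescribed primitive root $a_i$. The ternary Goldbach case is due to Frei, Koymans and Sofos [FKS]. Like Hooley's work on Artin's conjecture [Ho], both assume the Riemann hypothesis for the fields $\mathbb Q(\zeta_k,a_i^{1/k})$.

There were two relevant advances in 2026. First, OpenAI's quasi-Riemann hypothesis was extended to all number fields.

**Theorem Z** (Cureton–Thorner [CT]; Liu [Li] lowers $31/32$ to $0.8749$). *No Dedekind zeta function has a zero with real part greater than $31/32$.*

Second, OpenAI's dilation graphs [O1] gave bilinear estimates for shifted primes. These led to the Poisson–Dirichlet law for the factors of $p-1$ [O2], and to $\gg x/\log^2x$ primes up to $x$ with any given admissible primitive root [O3]. Lü, Wang and Wu [LWW] proved that $\sum_{p\le x}\mu(p+2)=o(\pi(x))$; see also [TP].

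Combining Theorem Z with [O2] gives a positive proportion of primes with a given primitive root, and hence long progressions of them. But positive density is not enough for systems that are not translation invariant, such as the ternary Goldbach system. These need information on nilsequences; see [BST].

### New results

Let $\chi_a$ be the Dirichlet character modulo $4|a|$ with $\chi_a(p)=(a/p)$ for odd primes $p$.

**Theorem 1.** *Fix $s,t,B,\eta>0$ and integers $a_1,\dots,a_t$ with $|a_i|\ge2$. Let $\Psi$ have finite complexity and size at most $B$ at scale $N$. Let $\Omega\subset[-N,N]^s$ be a convex set of volume at least $\eta N^s$ on which every $\psi_i$ is positive. Suppose that for each positive multiple $W$ of $4a_1\cdots a_t$ there is $\nu\in\mathbb Z^s$ such that, for all $i$,*

- (L1) $(\psi_i(\nu),W)=1$;
- (L2) $\chi_{a_i}(\psi_i(\nu))=-1$;
- (L3) $(\psi_i(\nu)-1,W)$ *is a power of $2$.*

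*Then for large $N$ there are $\gg N^s/(\log N)^t$ points $n\in\Omega\cap\mathbb Z^s$ for which each $\psi_i(n)$ is a prime with primitive root $a_i$. If only* (L1) *is assumed, the same holds with $a_i$ generating a subgroup of index $O(1)$ modulo $\psi_i(n)$.*

**Corollary.** *(a) Every large $N\equiv3\pmod 6$ is a sum of three primes with primitive root $2$.*

*(b) For every $a\le-2$ and every $k$, there are infinitely many $k$-term progressions of primes with common difference $p+1$, where $p$ is prime and $a$ is a primitive root of $p$ and of all $k$ terms.*

For (a), every odd class modulo $8$ is a sum of three classes $\pm3$, and $2+2+2\equiv0\pmod3$. Cauchy–Davenport handles the primes $\ge5$. For (b), evaluate the forms $n,n+d,\dots,n+(k-1)d,d-1$ at $(-1,0)$.

Theorem 1 falls short of the conditional theorem in [FT] in two ways. It gives no asymptotic formula, and (L3) is not a necessary condition. The opening example of [FT] violates (L3) at the prime $3$, so there we obtain only bounded index.

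Put $L=\log x$. Call $F=F_x:\mathbb Z\to[-1,1]$ *admissible* if:

- (F1) for each prime $L\le\ell\le\exp\sqrt L$ there is a sign $\epsilon_\ell$ with $F(\ell n)=\epsilon_\ell F(n)$ whenever $n\ge1$ and $\ell\nmid n$;
- (F2) for each fixed $E$, the mean of $F$ on every progression in $[1,x]$ with at least $xL^{-E}$ terms is $O_E(L^{-1/2})$.

The Möbius and Liouville functions are admissible.

**Theorem 2.** *Let $F$ be admissible, and fix an integer $c\ne0$ and constants $D,E$.*

*(a) Uniformly for progressions $\mathcal I\subset[1,x]$ with at least $xL^{-E}$ terms, and nilsequences $\xi$ of dimension and degree at most $D$ and complexity at most $L^E$,*
$$\sum_{n\in\mathcal I}\Lambda(n)F(n-c)\xi(n)=o\Big(\sum_{n\in\mathcal I}(\Lambda(n)+1)\Big).$$

*(b) Let $\Psi$ have finite complexity and bounded size at scale $x$. Let $\Omega\subset[-x,x]^s$ be convex with $\Psi(\Omega)\subset(0,x]^t$. Then, for arbitrary $F_2,\dots,F_t:\mathbb Z\to[-1,1]$,*
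$$\sum_{n\in\Omega\cap\mathbb Z^s}F(\psi_1(n)-c)\prod_{i\ge2}F_i(\psi_i(n))\prod_{i\ge1}\Lambda(\psi_i(n))=o(x^s).$$

The case $\xi=1$ of (a) recovers the theorem of [LWW]. To our knowledge (a) is new already for $\xi(n)=e(\alpha n)$.

**Theorem 3.** *There is a constant $C$ such that, for infinitely many primes $p$, the number $p-1$ has a prime factor exceeding $p/(\log p)^C$.*

The Poisson–Dirichlet law gives $p^{1-\varepsilon}$ here.

Theorem Z is the only result from 2026 that we use, and it enters only in §7. Theorems 2 and 3 do not depend on it.

### Method

We borrow three ideas from [O1, O2]:

- factor out small primes ("marks") and apply Cauchy–Schwarz to reach a determinant equation;
- pad the resulting graph with further marks;
- compare the graph with its major arcs.

These ideas build on [MR, HR]. We prove expansion differently, by applying the matrix Chernoff inequality to one large mark along a unipotent orbit. This argument is short, allows marks of size $L^{O(1)}$, and tolerates a nilsequence twist. It reduces the twisted problem to cancellation along cycles of length six.

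## 2. Three lemmas

Throughout, $x$ is large, $\ell$ denotes a prime, $\tau$ is the divisor function and $c_q$ is the Ramanujan sum. Divisor sums in progressions are bounded by Shiu's theorem [Sh]. Put
$$Z=\exp(L^{1/7}),\qquad Y_0=\lceil\exp(L^{3/10})\rceil .$$

We use the terminology of [GT2]. A nilsequence of *complexity at most $R$* is $\xi(n)=\Phi(g(n)\Gamma)$, where $g$ is a polynomial sequence, $G/\Gamma$ has an $R$-rational Mal'cev basis, $|\Phi|\le1$ and $\|\Phi\|_{\rm Lip}\le R$. We extend $g$ to $\mathbb R$ through its polynomial Mal'cev coordinates.

We call $\xi$ *$R$-minor* if $\int\Phi=0$ and no nontrivial horizontal character $\eta$ has $|\eta|\le R$ and $\|\eta\circ g\|_{C^\infty[x]}\le R$. Dimensions and degrees are at most $D$. The positive constants $c_0,c_1,c_2,C_0,C_1,C_2$ depend only on $D$.

**Lemma 4.** *Let $y_p$, for $p\in\mathcal P_1\sqcup\mathcal P_2$, be independent random variables with finitely many values. Let $\mathsf A$ be a matrix with blocks $\mathsf A_{pp'}(y_p,y_{p'})$ of fixed sizes, where $p\in\mathcal P_1$ and $p'\in\mathcal P_2$. Let $\mathsf T$ have blocks indexed by $(p,i),(p',i')$, equal to*
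$$\big(\mathbb P(y_p=i)\,\mathbb P(y_{p'}=i')\big)^{1/2}\mathsf A_{pp'}(i,i'),$$
*and suppose that $\mathsf T$ has at most $e^L$ rows and columns. Suppose that $\mathsf A=\mathsf A^{(1)}+\mathsf A^{(2)}$, with summands of the same form, where:*

- *every row and column of every block of $\mathsf A^{(r)}$ has $\ell^1$-norm at most $\kappa_r$;*
- *every row and column of $\mathsf A^{(r)}$ has expected $\ell^1$-norm at most $\rho_r$, given any value of its own variable $y_p$.*

*Then, with probability $1-O(e^{-L})$,*
$$\|\mathsf A\|^2\ll\|\mathsf T\|^2+\sum_{r=1,2}L\kappa_r(\rho_r+L\kappa_r).$$

*Proof.* We use the matrix Chernoff inequality [Tr, Theorem 1.1]. If $S$ is a sum of independent positive semidefinite matrices of norm at most $R$ and dimension at most $e^L$, then $\|S\|\le e^2\|\mathbb ES\|+3LR$ outside an event of probability $e^{-2L}$.

Let $\mathsf A'$ have the random rows of $\mathsf A$ and the weighted columns $(p',i')$ of $\mathsf T$. Its block rows are independent, and $\mathbb E\,\mathsf A'^*\mathsf A'=\mathsf T^*\mathsf T$. By the weighted Schur test, each block row has squared norm $\ll\sum\kappa_r\rho_r$. Hence $\|\mathsf A'\|^2\ll\|\mathsf T\|^2+L\sum\kappa_r\rho_r$ with the required probability. By the scalar inequality and a union bound, we may also assume that every column of $\mathsf A^{(r)}$ has $\ell^1$-norm $\ll\rho_r+L\kappa_r$, for every value of its own variable.

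Fix such a choice of $(y_p)_{p\in\mathcal P_1}$. The block columns of $\mathsf A$ are now independent, with squared norm $\ll\sum\kappa_r(\rho_r+L\kappa_r)$, and $\mathbb E\,\mathsf A\mathsf A^*=\mathsf A'\mathsf A'^*$. Apply the inequality again. ∎

**Lemma 5.** *Let $\xi$ have complexity $L^{O(1)}$ and let $A,B\in\mathbb Z^4$. Any interval of $Y_0$ integers can be partitioned into progressions $\{y_0+qj\}$ of length at least $Y_0^{c_0}$ with the following property. For every positive integer $f\le Z$ and every $t\in f^{-1}\mathbb Z^4$ with $|t|\le Z^2$, the function*
$$j\mapsto\xi\big(t\cdot(A+(y_0+qj)B)\big)$$
*is within $Z^{-10}$ of a $1$-bounded function of period $f^{C_0}$.*

*Proof.* Given boundedly many real polynomials of bounded degree, a progression of length $Y$ splits into progressions of length $\ge Y^{c'}$ as follows. In the new parameter, each polynomial is a polynomial with integer coefficients plus one that stays within $Y^{-c'}$ of a constant in $[0,1]$. Indeed, for a leading term $\alpha y^d$, Weyl's inequality gives $q\le Y^{1/2}$ with $\|q^d\alpha\|\le Y^{-c''}$. Pass to short progressions of difference $q$, and induct on the degree and the number of polynomials.

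In Mal'cev coordinates, $(\varepsilon\gamma)_i=\varepsilon_i+\gamma_i+R_i(\varepsilon_{<i},\gamma_{<i})$, where $R_i$ is a rational polynomial of bounded degree and height $L^{O(1)}$ [GT2, Lemma A.3]. Solve
$$g\big(t\cdot(A+(y_0+qj)B)\big)=\varepsilon(j,t)\gamma(j,t)$$
one coordinate at a time, applying the previous paragraph to the coefficient of each monomial in $t$. The coordinates of $\gamma$ then lie in $\mathbb Z[j,t]$, and $\varepsilon(j,t)$ stays within $Z^{O(1)}Y_0^{-c'}$ of $\varepsilon(0,t)$.

The coordinates of $\gamma(j,t)^{-1}\gamma(j',t)$ are rational polynomials divisible by $j-j'$, with a common denominator $q_0\le L^{O(1)}$. So $\gamma(j,t)\Gamma$ has period $q_0f^{C_0}$. Split each progression into classes modulo $q_0$, and use the right invariance of the metric. ∎

**Lemma 6.** *Let $L\le P\le L^{O(1)}$ and $\delta=P^{-c_1}$. Let $\xi$ be $P^{C_1}$-minor and of complexity at most $1/\delta$. Let $\mathcal B=\prod[-B_i,B_i]$ be a box in at most three variables, with all $B_i\ge P$. Let $\lambda_1,\dots,\lambda_r$, with $r\le12$, be rational polynomials of degree at most $7$ without constant term. Let $Y\ge\exp(L^{1/4})$ and $SY=xP^{O(1)}$. Suppose that, with absolute exponents:*

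1. *$|\lambda_k|\le SP^{O(1)}$ on $\mathcal B$, and every monomial occurring in a $\lambda_k$ is at least $SP^{-O(1)}$ at the point $(B_i)$;*
2. *for each $k$ there is an integer point of size $P^{O(1)}$ at which $\lambda_k$ has a nonzero value of height $P^{O(1)}$ and the other polynomials vanish.*

*Let each $\xi_k$ be $\xi$ or $\bar\xi$. Among the integer points $\mathbf b\in\mathcal B$ where all $\lambda_k(\mathbf b)$ are integers, all but $\delta|\mathcal B|$ satisfy*
$$\Big|\sum_{1\le y\le Y'}\prod_k\xi_k(\lambda_k(\mathbf b)y+\mu_k)\Big|\le\delta Y$$
*for all $Y'\le Y$ and all integers $|\mu_k|\le xP^{O(1)}$.*

*Proof.* Suppose not. Apply the quantitative Leibman theorem [GT2, Theorem 2.9] on $(G/\Gamma)^r$, and pigeonhole. We obtain horizontal characters $\eta_k$ of modulus $\delta^{-O(1)}$, not all trivial, such that
$$\Big\|\sum_k\eta_k\circ g(\lambda_k(\mathbf b)y+\mu_k)\Big\|_{C^\infty[Y]}\le\delta^{-O(1)}$$
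for $\delta^{O(1)}|\mathcal B|$ points $\mathbf b$, with $\mu_k$ depending on $\mathbf b$.

Write $\eta_k\circ g(n)=\sum_jf_{k,j}n^j$. We show by downward induction on $j\ge1$ that $\|qf_{k,j}\|\le P^{O(1)}x^{-j}$ for all $k$ and some positive integer $q\le P^{O(1)}$.

The coefficient of $y^j$ above is $\sum_k\lambda_k(\mathbf b)^j\sum_{i\ge j}\binom ijf_{k,i}\mu_k^{i-j}$. So the inductive hypothesis gives
$$\Big\|q\sum_kf_{k,j}\lambda_k(\mathbf b)^j\Big\|\le\varepsilon:=P^{O(1)}(S/x)^j$$
at these points. The multivariable Vinogradov lemma [GT3, Proposition 2.3] applies in a suitable orthant, since for small $c_1$ all sides exceed a large power of $1/\delta$. It shows that, after multiplication by an integer $\le\delta^{-O(1)}$, the coefficient of $\mathbf b^I$ in this polynomial is within $\varepsilon\delta^{-O(1)}B^{-I}\le P^{O(1)}x^{-j}$ of an integer. Evaluating at the points in (2) completes the induction.

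A nontrivial $q\eta_k$ now contradicts the assumption that $\xi$ is $P^{C_1}$-minor. ∎

## 3. The bilinear estimate

Fix a large integer $K$. Let $U_1<\dots<U_K$ and $P$ be powers of $2$, bounded by a fixed power of $L$. Put $U=U_1\cdots U_K$ and assume
$$U_1\ge L^K,\qquad P\ge U^{C_2}.\tag{1}$$
Let $\mathcal U_i$ and $\mathcal P$ be the sets of primes in $(U_i,2U_i]$ and $(P,2P]$.

A *mark* is a number $a=pu$, where $p\in\mathcal P$ and $u$ is a product of one prime from each $\mathcal U_i$. Given signs $\epsilon_\ell$, extend them multiplicatively and put
$$\mathcal S(G)=\sum_h\Big|\sum_a\epsilon_aG(ah+c)\Big|^2 .$$

**Proposition 7.** *Let $x/P\le MN\le x$, $N\ge x^{1/30}$ and $M\ge N\exp(L^{1/3})$. Let $\alpha,\beta$ be supported on $(M,2M]$ and $(N,2N]$, and be bounded by $L\tau$. Assume one of the following.*

*(a) $\xi=1$, and for every fixed $A$,*
$$\sum_{m\equiv r\,(q)}\alpha_mm^{it}\ll_AML^{-A}\qquad(q\le L^A,\ r\in\mathbb Z,\ |t|\le x^2),\tag{2}$$
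*or the analogous estimate holds for $\beta$.*

*(b) $\xi$ is $P^{C_1}$-minor and has complexity at most $P^{c_1}$.*

*Then $\mathcal S((\alpha*\beta)\xi)\ll xPU\,L^{O(1)-K/16}$, where the $O(1)$ is absolute.*

The proof occupies §§3–5. Put $X=MN$. Exponents in $U^{O(1)}$ and $L^{O(1)}$ are absolute, and $C_2$ is large. A quantity is *negligible* if it is $O(XP)$.

### 3.1 The graph

Expand the square, with marks $a=p'u'$ and $b=pu$. Each pair of marks contributes $\ll XL^{O(1)}/(PU)$. The non-coprime pairs form a proportion $O(L^{1-K})$, so we discard them.

For coprime $a,b$, there is an $h$ with $mn=ah+c$ and $rs=bh+c$ exactly when
$$pu(mn-c)=p'u'(rs-c).\tag{3}$$
By averaging over partitions $\mathcal P=\mathcal P_1\sqcup\mathcal P_2$, we may assume $p\in\mathcal P_1$ and $p'\in\mathcal P_2$.

A *left vertex* is $v=(p,z,s)$ with $p\in\mathcal P_1$, $z\in\mathbb Z$ and $N<s\le2N$. A *right vertex* $w=(p',z',n)$ is defined likewise with $\mathcal P_2$. They are *real* if $z=pm$, respectively $z'=p'r$, with integers $m,r$. For real vertices put
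$$f(v)=\epsilon_p\alpha_m\bar\beta_s,\qquad f'(w)=\epsilon_{p'}\bar\alpha_r\beta_n,$$
and call $\xi(mn)\bar\xi(rs)$ the *twist*.

A *type* is a coprime pair $(u,u')$. Given a type, the *vectors* of $v$ and $w$ are $(uz,s)$ and $(u'z',n)$, and their *slopes* are $uz/s$ and $u'z'/n$. Put
$$\det(v,w)=uzn-u'z's,\qquad\Delta(v,w)=\det(v,w)-c(up-u'p').$$
Join $v$ and $w$ by a *sparse edge* of this type, of weight $1$, if $\Delta=0$. For real vertices this is (3).

In case (a) only, we also join them by a *dense edge* of weight $-\mathfrak m(\Delta)$ if $|\Delta|<H$, where
$$Q=U^4,\quad H=\lfloor P/Q^2\rfloor,\quad \mathfrak m(j)=\frac1H\Big(1-\frac{|j|}H\Big)_+\sum_{q\le Q}c_q(j).$$
Note that $|\mathfrak m|\le Q^2/H$.

An edge is real if both its ends are. A real edge *contributes* $\epsilon_u\epsilon_{u'}f(v)f'(w)$ times its weight and its twist. We must bound the total contribution of the sparse edges.

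A real edge is *supported* if $M<m,r\le2M$. The *mass* of a set of edges is the sum of their absolute weights. Cauchy–Schwarz and divisor bounds give the following.

**Deletion principle.** A set of supported sparse edges of mass $\varepsilon XPU$ contributes $\ll\varepsilon^{1/2}XPUL^{O(1)}$. Any set of supported edges of mass $\varepsilon XP$ contributes $\ll\varepsilon^{1/2}XPU^{O(1)}$.

For the second statement, note that for fixed $a,b$ each value of $mn$ allows at most one value of $rs$.

### 3.2 The dense edges contribute negligibly

This step follows [MR]. Fix a type. We may lose factors $U^{O(1)}$, so we expand the Ramanujan sums and restrict all variables to residue classes modulo $q$.

Write $(H-|j-j'|)_+=\int1_{y<j,j'\le y+H}\,dy$ and apply Cauchy–Schwarz. For a sequence $b(j)$ supported on $j\asymp\Xi$, the Saffari–Vaughan argument [SV] and Plancherel's theorem give
$$\int\Big|\sum_{y<j\le y+H}b(j)\Big|^2dy\ll\Xi\int\Big|\sum_jb(j)j^{it}\Big|^2\min\Big(\frac H\Xi,\frac1{|t|}\Big)^2dt .$$
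Here $j=pu(mn-c)$ and $\Xi=XPU$. It therefore suffices to show, for a large absolute $C$, that
$$\int|\mathcal R(t)\mathcal G(t)|^2\min(1,X^2/t^2)\,dt\ll P^2X^2U^{-C},\tag{4}$$
where $\mathcal R(t)=\sum\epsilon_pp^{it}$ runs over a subset of $\mathcal P$ and $\mathcal G(t)=\sum\alpha_m\beta_n(mn-c)^{it}$.

By van der Corput's estimates there is an absolute $\eta\in(0,1/100)$ such that
$$\sum_{R<n\le2R}n^{it}\ll\frac R{1+|t|}+Rx^{-8\eta}\qquad(x^{1/30}\le R\le x,\ |t|\le2x^2).\tag{5}$$
The mean value theorem for $\mathcal G$ disposes of the range $|t|>XP^\eta$ in (4), and of the set where $|\mathcal R(t)|\le P^{1-\eta}$.

Let $\mathcal T$ be a $1$-separated subset of the remaining range. The discrete mean value theorem for $\mathcal R^j$, with $j=\lceil2L/\log P\rceil$, gives
$$|\mathcal T|\ll L\,2^jj!\,P^{2j\eta}\le x^{7\eta},$$
because $L\le P^\eta$.

For $t\in\mathcal T$ and $k\asymp X$, Fourier inversion gives $(1-c/k)^{it}=\int w_t(t')k^{it'}dt'$ with $w_t(t')\ll P/(1+t'^2)$. The range $|t'|>x$ is trivially admissible. For $|t'|\le x$, bound one of the two Dirichlet polynomials at $t+t'$ by (2). If the other has length $R$, then (5) and the Halász–Montgomery inequality [IK, Chapter 9] bound its square sum over $\mathcal T+t'$ by $R^2L^{O(1)}$.

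Thus $\sum_{t\in\mathcal T}|\mathcal G(t)|^2\ll_AX^2L^{-A}$, which proves (4). It now suffices to bound the contribution of all edges together.

### 3.3 Good vertices

Call $(p,z,s)$ *good* if $p\nmid s$ and the lattice $\{(i,j):zi\equiv j\pmod s\}$ has no nonzero point with $|i|\le NP^{-2/3}$ and $|j|\le P^{1/3}$. The same definition applies to right vertices.

Put $\omega=1/\lfloor N^2/(PU)\rfloor$. On an edge $\det\ll PU$, so the two slopes differ by $O(\omega)$.

**Lemma 8.**

1. *Fix a type and a good vertex. There are powers of two $I_1,I_2$ with $I_1I_2\asymp PU$ and $P^{1/3}\ll I_i\ll UP^{2/3}$, and a positively oriented basis of $\mathbb Z^2$, as follows. Every vertex with slope within $O(\omega)$ of the given one has a vector with coordinates bounded by $I_1,I_2$. The second components $\sigma_i$ of the basis vectors are $O(N/I_i)$.*
2. *A good vertex lies on $O(P/U)$ sparse edges of each type. The dense edges at it have mass $\ll PU^{O(1)}$.*
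3. *A good real vertex lies on at most one real sparse edge whose other end has a given prime. The real dense edges with this property have mass $\ll P^{-1/3}U^{O(1)}$.*
4. *The supported edges with a bad end have mass $\ll XP^{2/3}U^{O(1)}$.*

*Proof.* The definitions are symmetric between left and right.

(1) For a good $(p,z,s)$, consider the body $|k_2|\le2N$, $|k_1s-uzk_2|\le CPU$. It has area $\asymp PU$ and contains all the vectors in question. Apply goodness to the points $(uk_2,\,uzk_2-k_1s)$. This shows that the first minimum is $\gg P^{-2/3}/U$. Take a basis attaining the successive minima and use Minkowski's second theorem.

(2) Fix a good $w=(p',z',n)$ and a type. On a sparse edge, $u\mid z's-cp'$. So $(z',u)=1$, and $s$ is fixed modulo $u$. If two neighbours differ by $u\sigma$ in $s$ and by $\pi$ in $p$, then $z'u'\sigma\equiv-c\pi\pmod n$.

The points $(u'\sigma,-c\pi)$ lie in a lattice of determinant $nu'$ and in a box of sides $O(N)$ and $O(P)$. By goodness the first minimum relative to this box is $\gg P^{-2/3}$. So there are $\ll P/U+P^{2/3}$ such points.

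For dense edges, (1) leaves $O(PU)$ possible vectors. For each vector, different primes give different values of $\Delta$, and $\sum_j|\mathfrak m(j)|\ll Q^2$.

(3) Let $w$ be good and real. Take two sparse neighbours $(p,pm_i,s_i)$, of types $(u_i,u_i')$. Then $rs_i-c=pu_ih_i$ and $m_in-c=p'u_i'h_i$. Since $p\nmid r$, we have $s_1-s_2=p\sigma$ with $r\sigma=u_1h_1-u_2h_2$. Multiplying by $p'u_1'u_2'$ gives
$$z'\cdot u_1'u_2'\sigma\equiv-c(u_1u_2'-u_2u_1')\pmod n .$$
Goodness forces $\sigma=0$ and $u_1u_2'=u_2u_1'$, so the two edges coincide.

Now take dense neighbours with a fixed type and fixed $p$. Differences $(\mu,\sigma,j)$ of their values of $(m,s,\Delta)$ satisfy $j=upn\mu-u'z'\sigma$. For two such differences, $j_1\sigma_2-j_2\sigma_1$ is divisible by $pn$ and is $O(HN)$, so it vanishes. The points $(u'\sigma,-j)$ therefore lie on a line in the lattice of $w$. By goodness there are $O(UP^{2/3})$ of them.

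(4) For $p\nmid s$, the number of $m\bmod s$ for which $(p,pm,s)$ is bad is $\ll NP^{-1/3}+NP^{-2/3}\tau(s)$. Including the vertices with $p\mid s$, we get for each $p$
$$\sum_{m\ll M,\ (p,pm,s)\text{ bad}}\Big(1+\frac{(pm,s)}P\Big)\ll XP^{-1/3}.\tag{6}$$

Fix $v$, a type and a value of $\Delta$, and put $g=(uz,s)$. As $p'$ varies, $\det$ takes distinct values of size $O(PU)$. Each must be divisible by $g$, and then it allows $O(g)$ pairs $(z',n)$. So the edges at $v$, real or not, have mass $\ll U^{O(1)}(P+(pm,s))$.

The translation $(z,z')\mapsto(z+pu's,\,z'+pun)$ preserves edges, badness and the reality of $v$. If $p'\nmid n$, it makes $w$ real once in every $p'$ steps. By (6), the edges with $v$ bad and $p'\nmid n$ have the stated mass. So do those with $w$ bad and $p\nmid s$.

The remaining edges have $p\mid s$ and $p'\mid n$. Then $pp'\mid\det$, so $\det=0$ and the edge is dense. The equation $pumn=p'u'rs$ has $\ll XPUL^3$ solutions in all, each of weight $\ll Q^4/P$. ∎

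We delete all bad vertices, at negligible cost. The *$i$-th cell* of type $(u,u')$ is the set of remaining edges of that type whose left slope lies in $[i\omega,(i+1)\omega)$. The translation
$$(z,z')\mapsto(z+u's,\ z'+un)\tag{7}$$
adds $uu'$ to all slopes and permutes the cells.

## 4. Expansion

### Lifting

Let $J=\lfloor L^{1/8}\rfloor$, and let $\mathcal D$ be the set of products of $J$ distinct primes from each $\mathcal U_i$. Its size and its elements are $Z^{o(1)}$.

A *lifted vertex* is a pair $(v,d)$ with $d\in\mathcal D$. An edge $(v,w)$ of type $(u,u')$ lifts to $((v,eu),(w,eu'))$ for each $e$ with $eu,eu'\in\mathcal D$. The number of such $e$ is
$$n_0=\prod_i\binom{|\mathcal U_i|-2}{J-1},\qquad\text{and}\qquad|\mathcal D|/n_0\ll UJ^{-K}.$$
We give each lifted edge $1/n_0$ of the mass and the contribution of the original. The deletion principle still holds.

### Windows

The *position* of $((p,z,s),d)$ is $dz/s$, and similarly on the right. The position of the lift by $e$ of the $i$-th cell is $ei\omega$. Divide $\mathbb R$ into windows of length $\omega'=1/\lfloor N^2/\sqrt Z\rfloor$. Every vertex of a lifted cell lies within $\omega'$ of the position of the cell.

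For a window $W\subset[0,1)$ and $y\in\mathbb Z$, let $\mathsf A(y)$ be the matrix of the real edges in lifted cells positioned in $W+y$. An edge has entry $\epsilon_u\epsilon_{u'}$ times its weight and its twist. Each lifted vertex occurs in at most three of these matrices. Only $0\le y\le\sqrt Z\,M/N$ matter, which gives $O(X)$ pairs $(W,y)$.

We index rows and columns independently of $y$. An index is a quadruple $(p,d,\zeta,s)$, with $\zeta/s$ within $\omega'$ of $W$ and $(\zeta,s)\le dP$. At time $y$ it stands for
$$\big((p,(\zeta+ys)/d,s),\,d\big)$$
if this is a good real lifted vertex. Otherwise its row or column is zero. Goodness implies the bound on $(\zeta,s)$, so no vertex is missed. By the spacing of Farey fractions there are at most $Z$ indices.

We shall show that, after deleting edges of small mass,
$$\|\mathsf A(y)\|\le L^2J^{K/2}\quad\text{for all but }O(XZ^{-10})\text{ pairs }(W,y).\tag{8}$$
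The exceptional pairs have negligible mass. The lifts of $f$ and $f'$ have squared norm $\ll|\mathcal D|XPL^{O(1)}$. So the other pairs contribute
$$\ll n_0^{-1}|\mathcal D|XPL^{O(1)}J^{K/2}\ll XPUL^{O(1)}J^{-K/2},$$
which proves Proposition 7.

### Making the twist periodic

Fix $W$, and split the range of $y$ into intervals of length $Y_0$. In case (a) these intervals are our *progressions*, and we take $C_0=1$.

In case (b), the vectors $(\zeta,s)$ have coordinates $O(\sqrt Z)$ in some basis of $\mathbb Z^2$. To see this, take a primitive vector parallel to one of them, and complete it by a vector with smaller second component. Hence, for fixed $A,B\in\mathbb Z^4$, each $mn=(\zeta+ys)n/(pd)$ has the form $t\cdot(A+yB)$, with $t\in(pd)^{-1}\mathbb Z^4$ and $|t|\le Z^2$. The same holds for $rs$. Partition each interval by Lemma 5, and replace the twists by their periodic approximations, at negligible cost.

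On a progression $y=y_0+qj$, call $p\in\mathcal P$ *frozen* if $p\mid q$. There are at most $L$ frozen primes, and none in case (a). Delete the edges involving one. By Lemma 8(3) their mass is $\ll L\,XP|\mathcal D|/n_0\ll XPU\,LJ^{-K}$, which is acceptable.

The entry of $\mathsf A$ between $(p,d,\dots)$ and $(p',d',\dots)$ is now periodic in $j$, with period $(pp'dd')^{C_0}\le Z$.

### The random model

Let the residues $y_\ell=j\bmod\ell^{C_0}$ be independent and uniform. Condition on those with $\ell\in\bigcup\mathcal U_i$. This determines which indices stand for good vertices, and all edges between them. A good vertex with unfrozen prime $p$ is then real with probability $1/p$, and this event depends only on $y_p$.

We are in the setting of Lemma 4, with $\mathsf A^{(1)}$ sparse and $\mathsf A^{(2)}$ dense. Only $O(J^KU)$ types occur at a given lifted vertex. So Lemma 8(2) and (3) give
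$$\kappa_1=1,\quad\rho_1\ll J^K,\quad\kappa_2\ll P^{-1/3}U^{O(1)},\quad\rho_2\ll U^{O(1)}.$$

The matrix $\mathsf T$ is a sum of matrices $\mathsf B$, one for each lifted cell. For a fixed type, each row and column meets $O(1)$ cells. Hence $\|\mathsf T\|\ll U^2\max\|\mathsf B\|$.

The matrix $\mathsf B$ of a cell of type $(u,u')$ lifted by $e$ depends only on $j\bmod(euu')^{C_0}$. As $j$ runs through one such class in the progression, the underlying cell runs through translates under (7). We call this family of cells a *strand*.

**Lemma 9.** *In case (a), $\|\mathsf B\|\le U^{-2}$ for every strand. In case (b), the supported edges in strands with $\|\mathsf B\|>U^{-2}$ have mass $\ll XP^{1-c_2}U^{O(1)}$.*

Granting this, delete those strands. The deletion preserves the periods of the entries, and now $\|\mathsf T\|\ll1$. By Lemma 4, $\|\mathsf A\|^2\ll L^2J^K$ with probability $1-O(e^{-L})$. We always have $\|\mathsf A\|\ll Z$. So, with $k=\lceil\log Z\rceil$,
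$$\mathbb E\operatorname{tr}(\mathsf A\mathsf A^*)^k\le Z\,(CL^2J^K)^k .$$

The trace is a sum of at most $Z^{2k}$ products, each of period at most $Z^{2k}$. Also $Z^{O(k)}=\exp(O(L^{2/7}))$ is far smaller than the length of the progression. So the average of the trace over the progression equals its expectation up to $o(1)$. Markov's inequality gives (8).

## 5. Proof of Lemma 9

### Case (a)

Up to sign, $\mathsf B$ has entries $(1_{\Delta=0}-\mathfrak m(\Delta))/\sqrt{pp'}$. Expand this function of $\Delta$ as a Fourier integral, and use Parseval's identity in $p$ and $p'$. This gives
$$\|\mathsf B\|\le P^{-1}\sup_\theta|1-\widehat{\mathfrak m}(\theta)|\cdot\big\|\big(e(\theta\det)\big)\big\|,$$
where the last matrix is indexed by the vectors in the box of Lemma 8(1).

That matrix is a tensor product of two matrices $(e(\pm\theta ij))$ with $|i|\le I_1$ and $|j|\le I_2$. Choose a reduced fraction with $q\le P/Q$ and $|\theta-r/q|\le Q/(qP)$. The standard bilinear bound shows that its norm is
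$$\ll(I_1I_2/q+I_1+I_2+q)\log P .$$

If $q>Q$, this is $\ll PU^{-3}\log P$, and $\widehat{\mathfrak m}\ll1$. If $q\le Q$, we use the trivial norm bound $O(PU)$. Since $\widehat{\mathfrak m}$ is a sum of normalised Fejér kernels centred at the Farey fractions of order $Q$, we then have
$$1-\widehat{\mathfrak m}(\theta)\ll(HQ/P)^2+Q^4/H^2\ll Q^{-2}.$$
In both cases we obtain $\|\mathsf B\|\le U^{-2}$.

### Case (b)

Fix a type and $e$. Take the initial segment of $y$-intervals needed to cover the supported edges. Its strands partition a range of $\asymp X$ consecutive cells. We prove
$$\sum_{\text{strands}}|\text{strand}|\cdot\operatorname{tr}(\mathsf B\mathsf B^*)^3\ll XP^{-c_2}U^{O(1)}.\tag{9}$$
A cell has $\ll P^3U^2$ edges, and each undeleted one is real with frequency $\ll P^{-2}$ along a strand. So (9) implies the lemma. Below, $\lesssim$ hides factors $P^\varepsilon U^{O(1)}$, with $\varepsilon>0$ arbitrarily small.

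**Counting hexagons.** The trace is a sum over *hexagons*, that is, closed walks $v_1w_1v_2w_2v_3w_3$ in a cell. Each contributes at most $P^{-6}$. The *shape* of a hexagon is the list of coordinates of its vectors $\mathbf z_i,\mathbf z_i'$ in the basis of Lemma 8(1).

Write $a_v=up$ and $a_w=u'p'$. On each edge $\det(v,w)=c(a_v-a_w)$. So the shape determines all differences of the $a$'s, and a hexagon is determined by its shape and any one of its primes. The walk closes only if
$$\det(A_1,A_1')+\det(A_2,A_2')=0,\qquad A_i=\mathbf z_i-\mathbf z_{i+1},\quad A_i'=\mathbf z_i'-\mathbf z_3'.$$

This is a vanishing sum of four products. If some product is nonzero, the divisor bound gives $\lesssim P^3$ solutions. Otherwise there are $\ll(I_1+I_2)^4\lesssim P^{8/3}$. Allowing for $\mathbf z_3$ and $\mathbf z_3'$, there are $\lesssim P^5$ shapes and $\lesssim P^6$ hexagons.

Call a hexagon *degenerate* if two vertices on the same side have equal primes or parallel vectors. By symmetry it is enough to consider $v_1$ and $v_2$.

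- If $A_1=0$, the equation has only $\lesssim P^{7/3}$ solutions.
- If $A_1\ne0$, then $p_1=p_2$ means $\det(A_1,\mathbf z_1')=0$, and parallelism means $\det(A_1,\mathbf z_2)=0$. These conditions confine $\mathbf z_3'$ or $\mathbf z_3$ to a line, which saves $P^{1/3}$.

So degenerate hexagons contribute $\lesssim P^{-1/3}$ to each trace.

**Passing to real hexagons.** The cells fall into $uu'/\omega\lesssim N^2/P$ orbits under (7). Each orbit $\mathcal O$ consists of $\asymp PM/(NU)$ consecutive translates in our range. Fix a representative of each orbit, with its basis.

Let $\mathfrak h$ be a nondegenerate hexagon in the representative, and let $\Pi$ be the product of its six primes. It is real for exactly one class of translates modulo $\Pi$.

Consider a strand in which none of these primes is frozen. By the Chinese remainder theorem, the term of $\mathfrak h$ in the trace is the average along the strand of
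$$1_{\mathfrak h\text{ real}}\cdot(\text{product of its six twists, alternately conjugated}),\tag{10}$$
up to $O(Z^{-9})$.

Let $\mathcal O_{\mathfrak h}$ be the union of the other strands in $\mathcal O$. The frequency with which $\mathfrak h$ is real is $1/\Pi+O(Z^{-9})$, both in $\mathcal O$ and in every strand outside $\mathcal O_{\mathfrak h}$. By subtraction, $\mathfrak h$ is real in at most $|\mathcal O_{\mathfrak h}|/\Pi+O(|\mathcal O|Z^{-9})$ cells of $\mathcal O_{\mathfrak h}$. Each strand has $\lesssim P^5$ hexagons with a frozen prime, so $\sum_{\mathfrak h}|\mathcal O_{\mathfrak h}|\lesssim|\mathcal O|P^5$.

Up to an error $\lesssim XP^{-1/3}$, the left side of (9) is therefore the sum of (10) over all orbits, all nondegenerate $\mathfrak h$ and all translates.

**Cancellation.** The real translates of $\mathfrak h$ are parametrised by an interval of at most $Y\asymp M/(NUP^5)$ integers. On this interval, (10) is a product of twelve factors $\xi$ or $\bar\xi$, evaluated at linear functions. There is one factor for each ordered pair $(v,w)$ of adjacent vertices, where $v$ may now lie on either side. By (7), its linear function has slope
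$$\lambda_{vw}=(uu')^{-2}\,s_vs_w\prod_{v'\ne v}a_{v'} .$$
Here $s_v$ is the second component of the vector of $v$.

Fix $I_1,I_2$ and the shape. Then $\lambda_{vw}$ is a polynomial in $(a_{v_1},\sigma_1,\sigma_2)$, and this point lies in a box of volume $\ll N^2$. Condition (1) of Lemma 6 holds with $S=N^2$.

For condition (2), let $w^-$ be the other neighbour of $v$. Choose $a_{v_1}$ so that $a_v=0$, and choose $\sigma\neq0$ so that $s_{w^-}=0$. Every slope except $\lambda_{vw}$ then vanishes. That slope is nonzero, because the six $a$'s are distinct and the vector of $w^-$ is parallel to neither that of $v$ nor that of $w$.

By Lemma 6, the sum over translates is at most $\delta Y$ outside a set of $O(\delta N^2)$ points of the box. The pair $(\sigma_1,\sigma_2)$ determines the basis up to an integer shear. Together with the shape it therefore determines the slope of $v_1$ modulo $1$, which leaves at most $uu'$ orbits. The total is
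$$\lesssim\frac{N^2}P\cdot P^6\cdot\delta Y+P^5\cdot\delta N^2\cdot Y\lesssim\delta X .$$
This proves (9), Lemma 9 and Proposition 7. ∎

## 6. Proof of Theorem 2

### 6.1 Decomposing $\Lambda$

Let $V=x^{1/25}$. Fix a smooth compactly supported $\Upsilon:\mathbb R\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Put $\lambda_d=\mu(d)\Upsilon(\log d/\log V)$ and $\vartheta=\lambda*1$. Then $\vartheta(1)=1$, and $\vartheta(m)=0$ for $1<m\le V$.

The identity $\Lambda*\vartheta=\lambda*\log$ gives a form of Vaughan's identity. For $n>V$,
$$\Lambda(n)=\Lambda^\sharp(n)+\vartheta(n)\log(n/x)-(\Lambda_{>V}*\vartheta_{>V})(n).\tag{11}$$
Here $\Lambda^\sharp=\theta*1$, and $\theta_d=\lambda_d\log(x/d)-(\Lambda_{\le V}*\lambda)(d)$ is $O(L)$ and is supported on $d\le V^3$.

We need two properties of $\vartheta$.

*Cancellation.* The function $\vartheta$ satisfies (2) on every subinterval of $(M,2M]$ with $V/2\le M\le x$, even for $|t|\le x^3$. Indeed $\vartheta=(\lambda-\mu)*1$ on $m>1$, and $\lambda-\mu$ is a smooth multiple of $\mu$ supported on $d>V$. The claim thus follows from the same estimate for $\mu$, a classical consequence of the Vinogradov–Korobov region and Siegel's theorem.

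*Small mean.* By Fourier inversion,
$$|\vartheta(m)|\ll\int\frac{\varrho_t(m)\,dt}{(1+|t|)^{10}},\qquad\varrho_t(m)=\prod_{\ell\mid m}\min\Big(2,\frac{(1+|t|)\log\ell}{\log V}\Big),\tag{12}$$
and $\sum_{\ell\le x}\varrho_t(\ell)/\ell\le2\log(2+|t|)+O(1)$. By Shiu's theorem, $|\vartheta|$ has mean $O(L^{-1}\log L)$ on every reduced progression in $[1,x]$ with modulus $L^{O(1)}$ and at least $x^{1/10}$ terms.

### 6.2 Type I estimates

Let the marks be as in §3. Put $R=L^K$ and $\Lambda_R(n)=\sum_{k\le R}\mu(k)c_k(n)/\varphi(k)$. For $n\equiv c\pmod a$,
$$\Lambda^\sharp(n)=\sum_{(k,a)=1}\theta_a(k)c_k(n),\qquad\theta_a(k)=\sum_{k\mid d,\ (d,a)=1}\frac{\theta_d}d\ll\frac{L^2}k .$$

For $k\le R$, average (11) against $e(-n/k)$ over this residue class. The Siegel–Walfisz theorem and the cancellation in $\vartheta$ give $\theta_a(k)=\frac a{\varphi(a)}\frac{\mu(k)}{\varphi(k)}+O_A(L^{-A})$. Hence
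$$\Lambda^\sharp(n)=\frac a{\varphi(a)}\Lambda_R(n)+T_a(n)+O_A(L^{-A}),\tag{13}$$
where $T_a$ is the part with $k>R$.

Let $|\gamma_a|\le1$. As a function of $h$, the sum $\sum_a\gamma_aT_a(ah+c)$ has coefficient $\sum_a\gamma_a\theta_a(k)e(rc\bar a/k)$ at the reduced frequency $r/k$. The squares of these coefficients sum to
$$\ll L^4\sum_{R<k\le V^3}k^{-1}\#\{(a,b):k\mid c(a-b)\}\ll L^5(PU)^2/R .$$
The large sieve now gives
$$\sum_{h\le2x/(PU)}\Big|\sum_a\gamma_aT_a(ah+c)\Big|^2\ll xPUL^{5-K}.\tag{14}$$

Next let $\xi$ be as in Proposition 7(b), and let $\mathcal I\subset[1,x]$ be a progression with difference $q<L^K$. We claim that
$$\mathcal S(\Lambda^\sharp1_{\mathcal I}\xi)\ll xPUL^{O(1)}\delta^{1/2}\ll xPUL^{-K}.\tag{15}$$
Expand the square and both divisor sums. The variable $h$ then runs over an interval and at most one class modulo $f=[q,d,d']$. Each $f$ arises from at most $\tau(f)^2$ pairs $(d,d')$.

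Apply Lemma 6 with the slopes $af$ and $bf$, and with $Y\asymp x/(PUf)$. The variables are $(a,b,f)$ for $f$ in a dyadic range above $P$, and $(a,b)$ for each smaller $f$. Cauchy–Schwarz removes the weight $\tau(f)^2$ and gives (15).

### 6.3 Proof of (a)

We induct on the dimension, for all $E$ at once. We may assume that $\mathcal I$ is a reduced progression contained in $[xL^{-E-2},x]$. After subtracting the mean of $\Phi$, we may also assume that $\xi=1$ or $\int\Phi=0$.

Fix $\varepsilon>0$ and take $K$ large in terms of $E$. Choose $K+1$ successive ranges of primes, all bounded by a fixed power of $L$, such that:

- each range is a union of dyadic intervals;
- the reciprocal sum $s_i$ of the $i$-th range is at least $K/\varepsilon^2$;
- any choice of one dyadic interval from each range satisfies (1).

Let $P_{\max}$ be the top of the last range.

Suppose that $\int\Phi=0$ but $\xi$ is not $P_{\max}^{C_1}$-minor. Then $g$ is not totally $L^{-O(1)}$-equidistributed [FT, Lemma 4.3]. By [GT2, Proposition 9.2], it is a product of a smooth sequence, a sequence in a proper rational subgroup, and a rational sequence. As in [GT4, §2], $[1,x]$ then splits into $L^{O(1)}$ progressions, on each of which $\xi$ is within $1/L$ of a nilsequence of smaller dimension and complexity $L^{O(1)}$. Very short pieces of $\mathcal I$ can be ignored, and the inductive hypothesis applies to the rest.

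So assume that $\xi=1$ or that $\xi$ is $P_{\max}^{C_1}$-minor. Let $a$ run over the products of one prime from each range. By Siegel–Walfisz, the weight
$$(s_1\cdots s_{K+1})^{-1}\sum_{a\mid n-c}1$$
has mean $1+o(1)$ and variance $O(\varepsilon^2)$ with respect to $\Lambda1_{\mathcal I}$. The $n$ with $\ell^2\mid n-c$ for some $\ell$ in our ranges contribute $o(1)$ to this mean. By (F1), it remains to show that
$$\sum_hF(h)\sum_a\epsilon_a(\Lambda1_{\mathcal I}\xi)(ah+c)=o(|\mathcal I|).$$

Insert (11), and split the convolution and the primes of $a$ into dyadic ranges. Note that $\sum_a1/a=O(1)$. There are four kinds of terms.

*Small terms.* Call a piece of the convolution *balanced* if the ratio of its two lengths is within $\exp(\pm L^{1/3})$. In these pieces the variable $k$ carrying $\Lambda$ satisfies $\sum\Lambda(k)/k\ll L^{1/3}$. By the small mean of $|\vartheta|$, the balanced pieces and the term $\vartheta(n)\log(n/x)$ contribute $\ll|\mathcal I|L^{-2/3}\log L$.

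*Unbalanced pieces.* Separate the variables in $1_{\mathcal I}(mn)$ by splitting into residue classes modulo $q$ and using the standard identity
$$1_{k\le y}=\int w(t)k^{it}\,dt\quad(k\in\mathbb N),\qquad w(t)\ll\min(L,\,1/|t|,\,x/t^2).$$
The range $|t|>x^2$ can be ignored. By Cauchy–Schwarz in $h$ and Proposition 7, these pieces contribute $\ll xL^{O(E+1)-K/32}=o(|\mathcal I|)$.

*The term $\Lambda^\sharp$, with $\xi$ minor.* Use Cauchy–Schwarz and (15).

*The term $\Lambda^\sharp$, with $\xi=1$.* Use (13). For $T_a$, separate $a$ from $h$ in the same way and apply (14). For the main part, write $\Lambda_R(n)=\sum_{d\mid n,\,d\le R}\theta'_d$ with $\theta_d'\ll(\log L)^2$. For fixed $a$ and $d$, the variable $h$ runs over a progression that is empty or has $\asymp|\mathcal I|/(ad)$ terms. By (F2), the contribution is $\ll|\mathcal I|L^{-1/2}(\log L)^3$. ∎

### 6.4 Proof of (b)

Let $W=\prod_{\ell\le\log\log\log x}\ell$ and $(b,W)=1$. Consider
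$$n\mapsto\tfrac{\varphi(W)}W\Lambda(Wn+b)F(Wn+b-c)1_{Wn+b\le x}.$$
A nilsequence in $n$ is a nilsequence of the same complexity in $Wn+b$. So by (a) this function has correlation $o(1)$ with every nilsequence of bounded complexity.

After discarding prime powers and very small $n$, this function and those attached to $F_2,\dots,F_t$ are dominated by the pseudorandom majorant of [GT1, Proposition 6.4]. By the relative inverse theorem ([GT1, Proposition 10.1] with [GTZ]), each of its Gowers norms is $o(1)$. The generalised von Neumann theorem [GT1, Proposition 7.1], summed over residue classes as in [GT1, §§4–5], gives (b). ∎

## 7. Proof of Theorem 1

Let $x=(s+1)(B+1)N$ and $\kappa=\log(40/39)$. Let $f(m)=1$ if $m\ge1$ has a prime factor exceeding $x^{39/40}$, and $f(m)=0$ otherwise.

**The function $F=f-\kappa$ is admissible.** Property (F1) holds with $\epsilon_\ell=1$. For (F2), divide out the common factor of the progression, which does not change $f$. Discard the terms below $xL^{-A}$, with $A$ large. For a reduced class modulo $q$ in an interval $I$, Siegel–Walfisz shows that the sum of $f$ is
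$$\frac1{\varphi(q)}\int_I\sum_{\substack{k<yx^{-39/40}\\(k,q)=1}}\frac{dy}{k\log(y/k)}+O(xL^{-A}).$$
By partial summation the inner sum is $\frac{\varphi(q)}q(\kappa+O(L^{-1/2}))$, which gives (F2).

**Tuples with large factors.** Let $w$ be a large constant and $W=4|a_1\cdots a_t|\prod_{\ell\le w}\ell$. Implied constants will not depend on $w$.

For each large prime $\ell$, conditions (L1) and (L3) exclude at most a proportion $2t/\ell$ of the classes modulo $\ell$. So a proportion $\gg(\log w)^{-2t}$ of the classes $\nu\bmod W$ satisfy (L1)–(L3).

For each such class, apply the Green–Tao–Ziegler theorem [GT1, GT4, GTZ] to $\Psi(Wn+\nu)$. Then use Theorem 2(b), with $c=1$, to replace each $f$ in turn by $\kappa$. For large $N$ we get
$$\sum_\nu\ \sum_{\substack{n\in\Omega\\ n\equiv\nu\,(W)}}\prod_i\Lambda(\psi_i(n))f(\psi_i(n)-1)\gg\frac{N^s}{(\log w)^{2t}}.\tag{16}$$

Prime powers can be ignored. Let $p=\psi_i(n)$ be a prime occurring in (16), and consider the index of $\langle a_i\rangle$ in $\mathbb F_p^\times$. By (L2) and (L3), the index has no prime factor $\le w$. Since $f(p-1)=1$, it has none in $(x^{1/40},x^{39/40}]$.

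Let $\mathcal E_i$ be the set of primes $p\le x$ whose index has a prime factor in $(w,x^{1/40}]$ or above $x^{39/40}$. Then $a_i$ is a primitive root modulo $p$ unless $p\in\mathcal E_i$.

**The exceptional primes are few.** An index above $x^{39/40}$ forces $p\mid a_i^j-1$ for some $j\le x^{1/40}$. This accounts for $O(x^{1/20})$ primes.

If a prime $\ell>w$ divides the index, then $p$ splits completely in $k_\ell=\mathbb Q(\zeta_\ell,a_i^{1/\ell})$. This field has degree $\ell(\ell-1)$, and the logarithm of its absolute discriminant is $O(\ell^2\log\ell)$. Theorem Z and the smoothed explicit formula [IK, Chapter 5] give
$$\sum_{N\mathfrak p\le x}\log N\mathfrak p\ll x+x^{31/32}\ell^2\log\ell .$$
Divide by the degree and sum over $w<\ell\le x^{1/40}$. This gives
$$\sum_{p\in\mathcal E_i}\log p\ll x/w+o(x).\tag{17}$$

**Removing them.** Let $R_i(m)$ be the sum of $\prod_{j\ne i}\Lambda(\psi_j(n))$ over $n\in\Omega$ with $\psi_i(n)=m$. The sum $\sum_m\Lambda(m)R_i(m)^2$ is a weighted count of prime values of the forms
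$$\psi_i(n),\quad\psi_j(n),\quad\psi_j(n+v)\qquad(j\ne i),$$
where $v$ lies in the kernel of the linear part of $\psi_i$. This system has finite complexity, so the sum is $O(N^{2s-1})$.

By Cauchy–Schwarz and (17), the tuples with some $\psi_i(n)\in\mathcal E_i$ have total weight $O(w^{-1/2}N^s)$. For large $w$ this is less than half of (16), which proves the first assertion.

If only (L1) holds, use all classes satisfying (L1). Add to $\mathcal E_i$ the primes $p$ with $\ell^w\mid p-1$ for some $\ell\le w$, where $w$ is an integer. The bound (17) still holds, and the remaining indices divide $\prod_{\ell\le w}\ell^w$. ∎

## 8. Proof of Theorem 3

Take $c=1$, all signs $+1$, and $K$ a large absolute constant. Fix one choice of $U_i,P$ satisfying (1), bounded by an absolute power of $L$. Consider
$$\Sigma=\sum_a\ \sum_{\substack{q\text{ prime}\\x/2<2aq+1\le x}}\Lambda(2aq+1)\log q .$$
Insert (11) and (13). As in §6.3, the unbalanced pieces and the terms $T_a$ contribute $O(x/L)$.

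Let $k\le R$ be squarefree. The mean of $c_k(2aq+1)$ over reduced classes $q\bmod k$ is multiplicative in $k$. It equals $-1$ at $2$, and $1/(\ell-1)$ at an odd prime $\ell$. By Siegel–Walfisz, $\Lambda_R$ therefore contributes
$$\Big(2\prod_{\ell>2}\big(1-(\ell-1)^{-2}\big)+o(1)\Big)\sum_a\frac x{4a}\gg\frac x{(\log L)^{K+1}}.$$

In the small terms, $2aq+1=km$, where $m$ carries $\vartheta$, and $k$ is $1$ or the $\Lambda$-variable of a balanced piece. The product $km$ determines $a$ and $q$. Also $m$ avoids one nonzero class modulo each prime $\ell\nmid k$ in $(2P,x^{1/4}]$.

Pollack's sifted form of Shiu's theorem [Po, Theorem 1.1] bounds the sum of $\varrho_t(m)$, over those $m\le y$ that avoid $\nu(\ell)\le1$ nonzero classes modulo each $\ell$, by
$$\ll\frac y{\log y}\exp\Big(\sum_{\ell\le y}\frac{\varrho_t(\ell)-\nu(\ell)}\ell\Big).$$
By (12), the sum of $|\vartheta(m)|$ is therefore $\ll(x/k)L^{-2}\log L$. So the small terms contribute $\ll xL^{-2/3}\log L$.

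Hence $\Sigma\gg x(\log L)^{-K-1}$. For every large $x$ there is thus a prime $p=2aq+1\in(x/2,x]$ with $q$ prime and $2a\le L^{O(1)}$. ∎
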